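\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\A}{\mathbf{A}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Lo}{\mathrm{L}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\hq}{/\!\!/}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
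\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\colim}{colim}

\title{Set-theoretic complete intersections in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14M10; Secondary 13C40, 14F42}

\begin{document}

\begin{abstract}
Over an infinite field of positive characteristic, we prove that every local complete intersection of pure codimension in affine space is a set-theoretic complete intersection.
This answers a question of Murthy over such fields, in all dimensions and codimensions.
The same holds in any smooth affine variety if the cycle class vanishes, and in codimension at least three it is enough that the class be torsion.
\end{abstract}

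\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A closed subscheme of pure codimension $c$ in an affine variety is a \emph{set-theoretic complete intersection} if its underlying set is the common zero set of $c$ functions.
In 1975 Murthy asked whether every local complete intersection in affine space has this property \cite{Mur}.
For curves the answer is positive, by work of Ferrand, Szpiro and Mohan Kumar (see \cite{MK}), and in positive characteristic Cowsik and Nori removed the local hypothesis \cite{CN}.
Boratyński settled the case of a trivial normal bundle \cite{Bor}.
Surfaces over $\overline{\F}_p$ were treated by Bloch--Murthy--Szpiro and by Das \cite{BMS,Das}; see also \cite{MZ}.
For a local complete intersection of positive dimension in $\A^N$, Lyubeznik showed that $N-1$ equations suffice \cite{Lyu}.

We answer Murthy's question over every infinite field of characteristic $p>0$, with no restriction on dimension or codimension (Corollary~\ref{cor:murthy}).
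The main theorem concerns vector bundles on smooth affine varieties: if the top Chern class vanishes, then the zero section is a set-theoretic complete intersection in the total space (Theorem~\ref{thm:main}).
The relevance of this case goes back to Boratyński \cite{Bor2}.
It yields a criterion in any smooth affine ambient variety (Theorem~\ref{thm:lci}).

Since only zero sets matter, we may pass to perfections, where Frobenius is a change of coordinates.
We first show that equations which exist up to homotopy can be rectified (\S\S\ref{ssec:tame}--\ref{ssec:glue}).
The gluing uses Quillen's patching method \cite{Qui2}, in a form close to Banecki's construction of sprays \cite{Ban}.
We then produce equations up to homotopy from Frobenius and the Dickson invariants of finite linear groups (\S\S\ref{ssec:weights}--\ref{ssec:proof}).
This part is modelled on Quillen's proof of the Adams conjecture \cite{Qui1} and on the use of the Lang map by Friedlander and Mislin \cite{FM}.
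It relies on the rational homotopy theory of motivic spheres due to Asok, Fasel and Hopkins \cite{AFH}.

\subsection{Conventions}

\subsubsection{}
Throughout, $k$ is an infinite field of characteristic $p>0$, and rings are $\F_p$-algebras.
A \emph{perfect polynomial} over $B$ is an element of the perfection $B[x_1,\dots,x_c]_\perf$.
Exponents and degrees lie in $\Z[1/p]$.
Perfect rings are reduced, so identities in them can be checked on points.
In a perfect ring, a sum of radical ideals is radical.
Hence a function on a closed subset $Z$ that vanishes on $Z\cap Z'$ lifts to a function vanishing on $Z'$.

\subsubsection{}
When $k$ is perfect, a \emph{sheaf} is a hypercomplete Zariski sheaf of spaces on smooth affine $k$-schemes, or on such schemes over a given base.
Limits, colimits and quotients $\hq$ are homotopical.
Equivalences are detected on stalks at local rings, which we denote by $R$.
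For a set-valued functor $P$ on algebras, $|P|$ is the sheaf associated with
\[ B\longmapsto P(B[\Delta^\bullet]_\perf). \]
We write $\Lo$ for the localization onto $\A^1$-invariant Zariski sheaves.
Both $\Lo$ and evaluation on an affine scheme commute with filtered colimits.

\section{Equations for the zero section}

\subsection{Main result and corollaries}

\begin{thm}\label{thm:main}
Let $E$ be a vector bundle of rank $c\geq2$ on a smooth affine $k$-scheme $Y$.
Suppose that $c_c(E)\in\CH^c(Y)$ vanishes, or that $c\geq3$ and it is torsion.
Then there are $c$ functions on the total space of $E$ whose common zero set is the zero section.
\end{thm}

\begin{cor}
In rank $c\geq3$, the zero section of $E$ is a set-theoretic complete intersection if and only if $c_c(E)$ is torsion.
\end{cor}

\begin{proof}
We may assume $Y$ connected.
If $c$ functions cut out the zero section with multiplicity $m$, then $m[Y]=0$ in $\CH^c(E)$, so $m\,c_c(E)=0$.
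\end{proof}

\begin{cor}
Let $B$ be any $k$-algebra and $P$ a projective module of rank $c-1\geq1$.
An ideal which is a quotient of $P\oplus B$ has the same radical as an ideal with $c$ generators.
\end{cor}

\begin{proof}
The module $P$ is pulled back from a smooth affine variety of idempotent matrices of rank $c-1$.
Apply the theorem there.
\end{proof}

Equations over $k_\perf$ descend to $k$ after raising them to a power of $p$.
So for the rest of this section we assume that $k$ is perfect.
We put $n=c-1$.

\subsection{Tame maps}\label{ssec:tame}

Let $M(B)$ be the set of $c$-tuples $f=(f_1,\dots,f_c)$ of perfect polynomials over $B$ with common zero set $\{x=0\}$.
It is a monoid under composition.
A map $(b_1x_1^{r_1},\dots,b_cx_c^{r_c})$, with units $b_i$ and exponents $r_i>0$, is \emph{diagonal}.
It is \emph{monomial} if all $b_i=1$.
Put $\mu_e=(x_1^e,\dots,x_c^e)$.

A \emph{move} adds to one entry of $f$ an element of the radical of the ideal generated by the other entries.
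We write $f\approx g$ if $f$ and $g$ are related by moves.
Multiplying the added term by a parameter turns a move into a path.
We call $f$ \emph{tame} if $df\approx d'$ for some diagonal maps $d,d'$.
Let $T(B)\subset M(B)$ consist of the maps that are tame Zariski locally on $\Spec B$.

\begin{lem}\label{lem:tame}
\leavevmode
\begin{enumerate}
\item If $f\approx g$, then $dfh\approx dgh$ for $d$ diagonal and $h\in M(B)$.
\item Tame maps form a submonoid. If $df$ is tame with $d$ diagonal, so is $f$. If $f$ is tame, then $\mu_ef$ is related by moves to a diagonal map for all sufficiently divisible $e$.
\item $\GL_c(B_\perf)\subset T(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
The first claim is checked on points.
Any diagonal map has $\mu_e$ as a diagonal left multiple for sufficiently divisible $e$.
If $df\approx d'$ and $d_1g\approx d_1'$, we can therefore write $d_2d'=d_3d_1$, and then $d_2dfg\approx d_3d_1'$.
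This gives (2).
Claim (3) is row reduction over a local ring.
\end{proof}

\begin{prop}\label{prop:homog}
Let $B$ be a $k$-algebra.
If the entries of $f\in M(B)$ are homogeneous, then $f\in T(B)$.
\end{prop}

\begin{proof}
We show that $f$ is tame when $B$ is perfect and semilocal.
In this proof variables and entries are indexed by $0,\dots,n$, the degree of $f_i$ is $a_i$, and all moves are homogeneous.
We use the following remark.
\begin{quote}
$(*)$ If $Z$ is a closed subscheme of an affine space, finite over $B$, and $a>0$, then every element of $\cO(Z)_\perf$ is represented by a perfect polynomial of degree $<a$.
\end{quote}
Indeed, for large $j$ the $p^j$-th power of the element comes from $\cO(Z)$, so it is represented in a degree bounded independently of $j$.

\emph{Step 1: normal form.}
Call $f$ \emph{normal} if it restricts to $(0,x_1^{a_1},\dots,x_n^{a_n})$ on $x_0=0$.
We reach this form by moves.
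Let $\Pi_j=\{x_0=x_{j+1}=\dots=x_n=0\}$, where $0\leq j\leq n$.
Suppose that $j\geq1$ and that $f$ has the required form on $\Pi_{j-1}$.
The equations $f_1=\dots=f_{j-1}=0$, $x_j=1$ define a finite $B$-scheme $Z\subset\Pi_j$.
The other entries form a unimodular row of length $\geq2$ on the semilocal scheme $Z$.
Elementary operations reduce it to the row with $1$ in place $j$ and zeros elsewhere.

Each operation is induced by a move.
To add a multiple of the $l$-th entry to the $i$-th, use $(*)$ to represent that multiple by a form of degree $a_i$ on $\Pi_j$ vanishing on $\Pi_{j-1}$.
This form vanishes on $\Pi_j\cap V(f_1,\dots,f_{j-1},f_l)$, so it lifts to the radical of $(f_1,\dots,f_{j-1},f_l)$.

After further moves modulo $f_1,\dots,f_{j-1}$, we have $f_j=x_j^{a_j}$ and $f_0=f_{j+1}=\dots=f_n=0$ on $\Pi_j$.
Moves modulo $f_j$ then give $f_i=x_i^{a_i}$ on $\Pi_j$ for $0<i<j$.

On normal tuples, let $\sim$ be the equivalence relation generated by raising an entry to a power, and by moves whose added term vanishes on $x_0=0$.
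It preserves tameness.
We prove by induction on $n\geq1$ that every normal tuple is equivalent to a diagonal one.

\emph{Step 2: exchange.}
Suppose $f_0=bx_0^eQ^r$, where $b$ is a unit, $e,r>0$, and $Q(x_0,x_n)$ is a form of positive degree, monic in $x_n$.
Then, with the other entries unchanged,
\[ (bx_0^eQ^r,\ f_n)\sim(b'x_0^{e'}f_n^{r'},\ Q) \]
for a unit $b'$ and some $e',r'>0$.
To see this, take powers so that the pair is $(bx_0^eV,U)$, where $U$ and $V$ are powers of $f_n$ and $Q$ of the same degree.
Then $V-U$ vanishes on $x_0=0$, and
\[ (bx_0^eV,U)\sim(bx_0^e(V-U),U)\sim(bx_0^e(V-U),V)\sim(-bx_0^eU,V). \]

\emph{Step 3: the case $n=1$.}
Put $t=x_1/x_0$.
Over a field, let $P_0$ be monic of degree $\delta$, and let $Q$ be prime to $P_0$ of degree $<\delta$.
Let $V_m$ be the space of polynomials of degree $<m$.
Call $(P_0,Q)$ \emph{regular} if $QV_m\cap V_{\delta-m}=0$ modulo $P_0$ for $0<m<\delta$.
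For $m=1$ this says that $Q=bP_1$ with $P_1$ monic of degree $\delta-1$.
For $m\geq2$, the $m$-th condition says that $AP_0+A'Q\in V_{\delta-m}$ has no nonzero solution with $A\in V_{m-1}$ and $A'\in V_m$.
This is also the $(m-1)$-st condition for $(P_1,\ P_0\bmod P_1)$, so that pair is regular too.
Consequently, if a pair over $B$ is regular over the residue fields at all maximal ideals, Euclid's algorithm runs over $B$ with unit leading coefficients.

Let $P$ be monic of degree $d$ over an infinite field, and let $v$ be prime to $P$.
We claim that $(P^2,v+Ph)$ is regular for general $h\in V_d$, the second entry being reduced modulo $P^2$.
Each condition is open, so it suffices to realize each separately.
For $m\leq d$ take $h=\zeta t^{d-m}$.
The relevant determinant is a polynomial in $\zeta$ with nonzero leading coefficient, because $Pt^{d-m}V_m$ is complementary to $V_{2d-m}$.
For $m>d$, the $m$-th condition for $Q$ is the $(2d-m)$-th condition for $Q^{-1}$.
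Inversion maps the coset $v+(P)$ bijectively to $v^{-1}+(P)$ modulo $P^2$, so the claim follows.

Now replace $f_1$ by a power that is the homogenization of a square $P_0=P^2$ of a monic polynomial.
For large $j$ let $v=f_0(1,t)^{p^j}$.
As $k$ is infinite and $B$ is semilocal, we can choose $Q\equiv v\bmod P$ with $(P_0,Q)$ regular at all maximal ideals.
Use the same letters for homogenizations.
For $j$ large, a move replaces $f_0$ by $x_0^eQ^{1/p^j}$ with $e>0$.
Exchange the entries by Step 2, replace $P_0$ by its remainder modulo $P_1$ by a move, and repeat.
The process ends with $f_0=bx_0^e$, and one more move makes the tuple diagonal.

\emph{Step 4: the case $n\geq2$.}
After taking powers, the entries are ordinary polynomials.
Put $t_i=x_i/x_0$, $F_i=f_i(1,t)$ and $v=f_0(1,t)$.
For a large power $q$ of $p$, replace $F_i$ by $F_i^q+v^pt_i$ for $1\leq i\leq n$.
This does not change the equivalence class.
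The new scheme $Z=V(F_1,\dots,F_n)$ is finite over $B$, and $v$ is invertible on it.
The Jacobian matrix is the scalar $v^p$, so $Z$ is étale.

Choose $\lambda_i\in k$ so that $t_n^p+\sum_{i<n}\lambda_it_i$ separates the geometric points of the closed fibres of $Z$.
By Nakayama's lemma it generates $\cO(Z)$.
Take $x_n+x_0^{1-1/p}\sum_{i<n}(\lambda_ix_i)^{1/p}$ as the new coordinate $x_n$.
This change is homogeneous and is the identity on $x_0=0$.
It therefore preserves $\sim$ and the class of each diagonal tuple.

As in $(*)$, large $p$-power powers of $v$ on $Z$ are now polynomials in $t_n$ of bounded degree.
They can be taken monic of positive degree, by adding a monic relation for $t_n$.
So a move replaces $f_0$ by $x_0^eQ^r$ with $Q(x_0,x_n)$ monic.
By Step 2 we may assume instead that $f_n=Q$.

Let $B'$ be the perfection of $B[t]/Q(1,t)$.
Substituting $x_n=tx_0$ in $(f_0,\dots,f_{n-1})$ gives a normal tuple over $B'$.
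By $(*)$, every form over $B'$ vanishing on $x_0=0$ lifts to such a form over $B$.
Moreover the substitution is a surjection onto $V(Q)$ on points.
So every normal tuple $g$ over $B'$ has a normal lift $(\tilde g,Q)$, unique up to $\sim$, and lifting respects $\sim$.
By induction, $f\sim(\tilde f_0,x_1,\dots,x_{n-1},Q)$, where $\tilde f_0$ involves only $x_0$ and $x_n$.
Step 3 applied to $(\tilde f_0,Q)$ finishes the proof.
\end{proof}

\subsection{Gluing}\label{ssec:glue}

Fix $Y$ and $E$.
For an $\cO(Y)$-algebra $B$, let $P_B$ be the perfection of the ring of functions on the total space $E_B$.
Let $S(B)$ be the set of $c$-tuples in $P_B$ that cut out the zero section.
A frame of $E$ identifies $S$ with $M$.
Let $S^t\subset S$ consist of the tuples that are locally tame.
By Lemma~\ref{lem:tame}, this condition does not depend on the frame.

\begin{prop}\label{prop:glue}
If $\Lo|S^t|$ has a section over $Y$, then $S(\cO(Y))$ is nonempty.
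\end{prop}

Let $\Gamma(B)$ be the group of automorphisms of the perfect affine $c$-space over $P_B$ that fix the origin.
It acts on $S(B)$, and every move is induced by one of its elements.
Let $O(B)\subset S(B)$ consist of the tuples which, locally on $\Spec B$, lie in the $\Gamma$-orbit of a map that is monomial in some local frame of $E$ on $Y$.
The functors $S$ and $O$ satisfy Zariski descent.

We need the following form of dilation.
Let $s\in B$, $u\in1+zB_s[z]$ and $\eta\in\Gamma(B_s[z]_u)$, with $\eta(0)=1$.
Then for large $N$, the element $\eta(s^Nz)$ extends to $\Gamma(B[z]_{u'})$ for some $u'\equiv1\bmod sz$, and the extension is trivial where $sz=0$.
To prove this, clear denominators in the finitely many coefficients of $u$, $\eta$ and $\eta^{-1}$.
The required identities can be checked separately on $s\neq0$ and on $s=0$.

\begin{lem}\label{lem:spray}
For $H\in O(B[y])$ there are $u\in1+zB[y,z]$ and $\eta\in\Gamma(B[y,z]_u)$ such that $\eta|_{z=0}=1$ and $H(y+z)=\eta H(y)$.
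\end{lem}

\begin{proof}
Let $J$ be the set of $s\in B[y]$ such that the assertion holds with $B[y]_s$ in place of $B[y]$.
If $H=\gamma f_0$ on $s\neq0$ with $f_0$ monomial, then $s\in J$: take $\eta=\gamma(y+z)\gamma(y)^{-1}$ and $u=s(y+z)/s(y)$.
So $J$ lies in no prime ideal, and it suffices to show that $J$ is an ideal.
It is clearly stable under multiples.

Let $s,t\in J$.
Dilation gives elements $\eta_s(y,z)$ and $\eta_t(y,z)$, defined on a neighbourhood of $z=0$ in $\Spec B[y,z]$, that carry $H(y)$ to $H(y+s(y)^Nz)$ and $H(y+t(y)^Nz)$.
Put $y'=y+z$.
On a neighbourhood of $z=0$ in $\Spec B[y]_{s+t}[z]$ we can write $s(y)^Na+t(y')^Nb=1$.
Then $y+s(y)^Naz=y'-t(y')^Nbz$.
The element $\eta_t(y',-bz)^{-1}\eta_s(y,az)$ shows that $s+t\in J$.
\end{proof}

\begin{lem}\label{lem:paths}
\leavevmode
\begin{enumerate}
\item Let $f\in O(B)$ and $H\in O(B_s[z])$ with $H(0)=f$. For large $N$, the family $H(s^Nz)$ extends to an element of $O(B[z])$ that equals $f$ where $sz=0$.
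\item Let $H_1,H_2\in O(B[y])$ with $H_1(0)=H_2(0)$. There is $H\in O(B[y,z])$ with $H(y,0)=H_1(y)$ and $H(0,z)=H_2(z)$.
\item Let $(s,t)=B$. Consider triples $(g,H,f)\in O(B_s)\times O(B_{st}[y])\times O(B_t)$ with $H(0)=g$ and $H(1)=f$. Every such triple is joined, by a family of triples over $\A^1$, to one in which $H$ is constant.
\end{enumerate}
In \textup{(2)} and \textup{(3)}, if the given paths are constant over a closed subset of $\Spec B$, then so are the resulting families.
\end{lem}

\begin{proof}
(1) By Lemma~\ref{lem:spray}, $H(z)=\eta(z)f$ near $z=0$.
Dilate $\eta$ to $\eta'$, and glue $\eta'f$ on $u'\neq0$ to $H(s^Nz)$ on $s\neq0$.

(2) Write $H_1(y)=\eta(y)H_1(0)$ on $u(y)\neq0$, with $u(0)=1$ and $\eta(0)=1$.
Apply (1) over $B[y]$, with $s=u$, to $H_1$ and the path $\eta(y)H_2(z)$.
We get $H$ extending $\eta(y)H_2(u(y)^Nz)$.
Where the given paths are constant, $\eta$ fixes their common value, so $H$ is constant.

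(3) By (1), $H(t^Nz)$ extends over $B_s[z]$ and $H(1-s^Nz)$ extends over $B_t[z]$.
Choose $\rho\in t^NB$ with $1-\rho\in s^NB$.
The required family, with parameter $\tau$, is
\[ \bigl(H(\tau\rho),\ H((1-\tau)y+\tau\rho),\ H(1-\tau+\tau\rho)\bigr).\qedhere \]
\end{proof}

Put $F(B)=O(B[\Delta^\bullet])$.
For a finite ordered simplicial complex $C$, let $B^C$ be the ring of piecewise polynomial functions on $C$.
It is the quotient of $B[y_v]_{v\in C_{(0)}}/(\sum y_v-1)$ defining the union of the algebraic simplices of $C$, where $C_{(0)}$ is the vertex set.

\begin{lem}\label{lem:complex}
Simplicial maps $C\to F(B)$ correspond to elements of $O(B^C)$.
\end{lem}

\begin{proof}
Compatible elements $f_\sigma\in O(B^\sigma)$ glue to $f\in S(B^C)$, and we must check that $f\in O(B^C)$.
Work in the local ring of a point, and let $\tau$ be the smallest simplex containing it.
Eliminate one coordinate belonging to $\tau$.
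The simplices $\sigma\supset\tau$ become coordinate subspaces, and the coordinate projections $r_\sigma$ onto them fix the point.
Let $f_0=r_\tau^*f_\tau$.
On each $\sigma$ we have $f=\gamma f_0$ with $\gamma\in\Gamma$, since $f_\sigma$ is in the orbit of a map independent of the coordinates.

Treat the simplices in order of dimension, and suppose that $f=f_0$ on those preceding $\sigma$.
For $v\in\sigma\setminus\tau$, the element $\gamma|_{y_v=0}$ fixes $f_0$.
Replace $\gamma$ by $\gamma\cdot(\gamma|_{y_v=0})^{-1}$ for each such $v$ in turn.
Then $\gamma$ is trivial on all these hyperplanes.
Applying $r_\sigma^*\gamma^{-1}$ makes $f=f_0$ on $\sigma$, and does not change $f$ on the preceding simplices.
Thus $f$ lies in the orbit of $f_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
We first show that $F$ is a sheaf.
By \cite[\S\S2.1, 3.2]{AHW1}, it suffices to show that
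\[ F(B)\longrightarrow F(B_s)\times^h_{F(B_{st})}F(B_t) \]
is a weak equivalence when $B$ is a smooth domain and $s,t$ are nonzero and comaximal.
The four simplicial sets form a square of inclusions, with $F(B)=F(B_s)\cap F(B_t)$.
Choose a weakly equivalent square of ordered simplicial complexes mapping to it, again with this property.

Let $(C,C_0)$ be a finite simplicial pair.
Let $h$ be a homotopy of maps from $C$ into the model of $F(B_{st})$, which starts in that of $F(B_s)$, ends in that of $F(B_t)$, and is stationary on $C_0$.
We must deform $h$, relative to $C_0$ up to a homotopy in $F(B)$, into a stationary homotopy.

Subdivide $C$ finely and take $m$ large.
Let $a_j(v)$ be the first vertex having maximal barycentric coordinate at $h(v,j/m)$.
By the usual Lebesgue number argument, $a_0,\dots,a_m$ are simplicial maps, and consecutive ones are contiguous.
They agree on $C_0$.
The chain of linear homotopies between them is linearly homotopic to $h$, through homotopies of the same kind.

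By Lemma~\ref{lem:complex}, this chain gives $g\in O(B_s^C)$, $f\in O(B_t^C)$ and a chain of $m$ paths in $O(B_{st}^C[y])$ from $g$ to $f$, constant over $C_0$.
Lemma~\ref{lem:paths}(2) replaces two consecutive paths by a homotopic single path, namely the restriction of $H$ to $y+z=1$.
So we may assume $m=1$.
Lemma~\ref{lem:paths}(3) then provides the required deformation.

Thus $F$ is a sheaf, and it is $\A^1$-invariant by construction.
Let $S_e\subset S^t$ consist of those $f$ for which, locally and in some frame on $Y$, the tuple $\mu_ef$ is related by moves to a diagonal map.
Then $S^t$ is the filtered union of the $S_e$, and $\mu_e$ maps $S_e$ to $O$.
A section of $\Lo|S^t|$ comes from some $\Lo|S_e|$, which maps to $F$.
So $F(\cO(Y))$ has a vertex.
\end{proof}

\subsection{Frobenius weights}\label{ssec:weights}

Let $Q_r=\GL_r/\GL_{r-1}$.
It is an affine space bundle over $\A^r\setminus0$.
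Let $\varphi$ be the endomorphism of $\GL_r$ or $Q_r$ that raises coordinates to the $p$-th power.
An abelian group with an endomorphism $\varphi$ has \emph{positive weights} if it is killed by a product of operators $\varphi^2-p^{2w}$ with integers $w\geq1$.
This property passes to subquotients, extensions and tensor products.
On a $\Q$-vector space with positive weights, $\varphi-1$ is invertible.

We use the following known results.
\begin{enumerate}
\item[(a)] For $Z=\GL_r$ or $Q_r$ and $B$ smooth, $Z(B[\Delta^\bullet])$ is the space of sections of the motivic localization of $Z$ \cite{AHW2}.
Strictly $\A^1$-invariant sheaves have no higher cohomology on $R$ \cite{Mor}.
Hence $\pi_i|Z|(R)=\pi_i^{\A^1}(Z)(R)[\varphi^{-1}]$.
\item[(b)] Finite projective modules over $R[\Delta^j]$ are free \cite{Lin}. Hence $|Q_r|\simeq|\GL_r|\hq|\GL_{r-1}|$.
\item[(c)] For $r\geq2$, the fundamental class $Q_r\to K(\Z(r),2r-1)$ is an isomorphism on rationalized $\A^1$-homotopy sheaves \cite[Theorem~5.3.3]{AFH}.
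\item[(d)] Universal homeomorphisms induce isomorphisms on motivic cohomology with $p$ inverted \cite[Theorem~2.1.1]{EK}.
For $Z$ smooth, the functor $B\mapsto Z(B_\perf)$ is the colimit of the relative Frobenius maps.
So $Z\to|Z|$ is an isomorphism on this cohomology, also after taking the product with a smooth scheme.
\end{enumerate}

\begin{lem}\label{lem:weights}
The groups $\pi_i|\GL_r|(R)$ have positive weights.
For $r\geq2$, the sequences
\[ 0\to\pi_i|\GL_{r-1}|(R)\to\pi_i|\GL_r|(R)\to\pi_i|Q_r|(R)\to0 \]
are rationally exact.
\end{lem}

\begin{proof}
For the first claim it suffices, by (b), to treat $Q_r$.
The case $Q_1=\Gm$ is clear.
For $r\geq2$, the map $\varphi^2$ on $Q_r\simeq\Sigma^{r-1}\Gm^{\wedge r}$ has degree $p^{2r}\in\mathrm{GW}(k)$.
Indeed, the $m$-th power map on $\Gm$ has degree $1+\langle-1\rangle+1+\cdots$, with $m$ terms \cite{Mor}.
For $m=p^2$ this equals $m$, since $2\langle-1\rangle=2$ in $\mathrm{GW}(\F_p)$, and $\langle-1\rangle=1$ if $p=2$.

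The space $Q_2\simeq\SL_2$ is both a suspension and a group.
By the Eckmann--Hilton argument, $\varphi^2$ acts on its homotopy sheaves by $p^4$.

For $r\geq3$, the motivic localization $X$ of $Q_r$ is simply connected, and its reduced $\A^1$-homology has positive weights.
Suppose that $\pi_j(X)$ has positive weights for $j\leq i$.
Multiplication by $m$ on an abelian group $A$ acts on each reduced homology group of $K(A,j)$ with a finite filtration on whose pieces it is $m^s$, $s\geq1$.
(Filter the group ring of a free simplicial model by powers of the augmentation ideal.)
By the Serre spectral sequence, the ordinary reduced homology sheaves of the Postnikov section $X_{\leq i}$ have positive weights.
By Morel's stable connectivity theorem, so do its reduced $\A^1$-homology sheaves.
The Hurewicz theorem gives $\pi_{i+1}(X)=H^{\A^1}_{i+2}(X_{\leq i},X)$, which completes the induction.

By (c), $\varphi^2$ acts on the rational homotopy groups of $|Q_r|(R)$ by exactly $p^{2r}$.
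On those of $|\GL_{r-1}|(R)$ its eigenvalues are $p^{2w}$ with $w<r$.
So the connecting maps vanish rationally.
\end{proof}

From now on $q$ runs through the numbers $p^{j!}$, $j\geq2$.
Let $\Lambda^r_q$ be the scheme $\GL_r$, where a matrix $\sigma$ is regarded as the additive operator $x\mapsto\sigma x^{(q)}$.
The group $\GL_r\times\Gm$ acts by $(g,\lambda)\sigma=\lambda g\sigma g^{-1}$, the products being composites of operators.
By Lang's theorem, $\Lambda^r_q\cong\GL_r/\GL_r(\F_q)$ as a $\GL_r$-scheme.

For $q'=q^m$, the $m$-fold composite defines a transition map $\Lambda^r_q\to\Lambda^r_{q'}$.
It is equivariant with respect to $(g,\lambda)\mapsto(g,\lambda^{(q'-1)/(q-1)})$.
Put $|\Lambda^r_\infty|=\colim_q|\Lambda^r_q|$.
The colimit of the groups $|\Gm|$ is $\cG=\Gm\otimes\Q$, and it acts on $|\Lambda^r_\infty|$.
Let $\Phi_r$ be the component of the identity matrix in $|\Lambda^r_\infty|$.

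\begin{lem}\label{lem:lang}
The action gives an equivalence $\cG\times\Phi_r\simeq|\Lambda^r_\infty|$.
For any base point and all sufficiently large $q$, we have $\pi_i|\Lambda^r_\infty|(R)=\pi_i|\Lambda^r_q|(R)\otimes\Q$.
In particular, the reduced integral homology groups of $\Phi_r(R)$ are $\Q$-vector spaces with positive weights.
\end{lem}

\begin{proof}
Take the identity matrix as base point.
On $\pi_i|\GL_r|(R)$, the transition map is $1+\varphi^a+\dots+\varphi^{a(m-1)}$, where $q=p^a$.
By Lemma~\ref{lem:weights}, it is rationally invertible.
The group has a finite filtration on whose pieces $\varphi$ is invertible and $\varphi^2=p^{2w}$.
On such a piece $p$ is invertible, and the transition map is $(q'^w-1)/(q^w-1)$.
Every prime $\ell\neq p$ divides infinitely many of these integers.
So the colimit is the rationalization.

In particular $\pi_0|\Lambda^r_\infty|=\cG$ via the determinant.
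Scalars act on it through the $r$-th power map, hence simply transitively.
This gives the decomposition, and translation by scalars handles the other base points.
Finally $\Phi_r(R)$ is a sequential colimit of connected $H$-spaces, so it is simple, and the last claim follows.
\end{proof}

\begin{lem}\label{lem:join}
Let $\cA$ be a pointed sheaf over a smooth affine scheme, with connected and rationally acyclic stalks.
Then the join $\cA*|\Lambda^r_\infty|$ becomes contractible after applying $\Lo$.
\end{lem}

\begin{proof}
The join is $(\cG\times\Phi_r)\wedge\Sigma\cA$.
The sheaf $\Phi_r\wedge\Sigma\cA$ has simply connected, acyclic stalks, so it is contractible.
By the cofibre sequence $\cG\to\cG\times\Phi_r\to\cG_+\wedge\Phi_r$, it remains to treat $\cG\wedge\Sigma\cA$.

The lowest homotopy sheaf of a simply connected, rationally acyclic sheaf is torsion.
We can kill it by coning off maps from Moore spaces $U_+\wedge M(\Z/m,i)$ with $i\geq2$, and this preserves rational acyclicity.
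Repeating this contracts $\Sigma\cA$.
It therefore suffices to show that each integer $m\geq1$ acts on $\Sigma^2\cG$ by an $\Lo$-equivalence.

We have $\Sigma\Gm\simeq\A^1/\Gm\simeq\PP^1$ after applying $\Lo$.
So $\Sigma^2\cG$ is the colimit of $\Sigma\PP^1$ along the power maps $[N]$.
We recall the formula for $[N]$ (cf.\ \cite[Proposition~B.1.4]{EHKSY}), to see that the Zariski topology suffices.
The map $z^N$ is homotopic to $z^{N-1}(z-1)$.
Its composite with the collapse to $\PP^1/(\PP^1\setminus0)$ factors through
\[ \PP^1/(\PP^1\setminus\{0,1\})=\PP^1/(\PP^1\setminus0)\vee\PP^1/(\PP^1\setminus1). \]
By Zariski excision and linear interpolation, the maps on the two summands are homotopic to $-z^{N-1}$ and $z-1$.
This pinch map is counital, so after one suspension it agrees with the usual comultiplication, by Eckmann--Hilton.

Hence $[N]=1+\langle-1\rangle[N-1]$ on $\Sigma\PP^1$, and $[2m]=m(1+\langle-1\rangle)$.
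For any $\Lo$-local pointed sheaf $\cZ$, it follows that $[2m]$ kills the kernel and cokernel of $m$ on the homotopy groups of $\mathrm{Map}_*(\Sigma\PP^1,\cZ)$.
So $m$ is an equivalence on the limit $\mathrm{Map}_*(\Sigma^2\cG,\cZ)$.
\end{proof}

\subsection{Dickson invariants}

The Dickson invariants $D=(D_1,\dots,D_r)$ are the polynomials over $\F_p$ defined by
\[ \prod_{a\in\F_q^r}(X-a\cdot x)=X^{q^r}+D_1(x)X^{q^{r-1}}+\dots+D_r(x)X. \]
They are $\GL_r(\F_q)$-invariant, homogeneous of degrees $q^r-q^{r-i}$, and have no common zero other than $0$.
Étale locally, an operator $\sigma\in\Lambda^r_q(B)$ is of the form $g^{-1}\circ(x\mapsto x^{(q)})\circ g$.
The map $D_\sigma=D\circ g$ does not depend on $g$, so it descends to $B$.
By homogeneity,
\[ D_{\lambda g\sigma g^{-1}}=\diag(\lambda^{w_1},\dots,\lambda^{w_r})\,D_\sigma\,g^{-1},\qquad w_i=\frac{q^r-q^{r-i}}{q-1}. \]
For $\sigma\in\Lambda^n_q$, put $\tilde D_\sigma=(D_\sigma(x_1,\dots,x_n),x_c)$, and let $\tilde D=\tilde D_1$.
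By Proposition~\ref{prop:homog}, we obtain maps $D\colon\Lambda^c_q\to T$ and $\tilde D\colon\Lambda^n_q\to T$ on $k$-algebras.

\begin{lem}\label{lem:h}
There is a tame map $h\in M(\F_p)$ with $D_{\sigma\oplus1}=h\tilde D_\sigma$ for all $\sigma\in\Lambda^n_q$.
There are also a monomial map $\nu_0$ and a power $q'$ of $p$ such that $\nu_0\tilde D\approx\mu_{q'-1}$, by moves over $\F_p$ involving only the first $n$ entries and variables.
\end{lem}

\begin{proof}
Let $\Psi$ be the product defining the invariants $y_1,\dots,y_n$ of $x_1,\dots,x_n$, and put $t=x_c$.
The product for $c$ variables is $\Psi(X)^q-\Psi(t)^{q-1}\Psi(X)$.
So $h_i=y_i^q-\Psi(t)^{q-1}y_{i-1}$, with $y_0=1$ and $y_c=0$.
Since $\tilde D$ is surjective on points, $h\in M(\F_p)$.

The map $h$ is weighted homogeneous, with $t$ of weight $1$, and $h_i\equiv y_i^q$ modulo $t$.
Thus $V(h_1,\dots,h_n)$ is a weighted cone over a finite $\F_p$-scheme, on which $t\neq0$ away from the vertex.
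On this cone, $h_c$ is a power of $t$ times a function whose values are roots of unity.
So a move replaces a power of $h_c$ by a power of $t$.
Further moves replace $h_i$ by $y_i^q$, and $h$ is tame.

By induction on the number of variables, the $n$-tuple $D$ is tame over $\F_p$.
Taking powers, we can remove the coefficients of the resulting diagonal map and make all $c$ exponents equal to a number $q'-1$.
\end{proof}

Let $\varphi_i$ raise the $i$-th coordinate to the $p$-th power.
Let $G\subset T$ be the group functor generated by $\GL_c$ and the $\varphi_i$.
Put
\[ \theta=\varphi_1\cdots\varphi_n\varphi_c^{-n},\qquad
\epsilon(\tau)=\prod_{i=1}^n\varphi_i\,s_i(\tau)\,\varphi_i^{-1}s_i(\tau)^{-1}, \]
where $s_i(\tau)=e_{ic}(\tau)e_{ci}(-\tau)e_{ic}(\tau)$.
Since $s_i(1)$ is a signed transposition, $\epsilon$ is a path in $G$ from $1$ to $\theta$.
Conjugation by $\theta$ acts as $\varphi$ on $\GL_n\oplus1$, and $\theta\tilde D_\sigma\theta^{-1}=\tilde D_{\varphi(\sigma)}$.
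If $f\in T(k)$ commutes with $\theta$, then $\omega(f)=\epsilon f\epsilon^{-1}$ is a loop at $f$ in the simplicial monoid $T(k[\Delta^\bullet])$.

\begin{lem}\label{lem:loop}
There are $\nu\in T(k)$ and a loop $\ell$ at $\nu h$ such that the loops $\nu h\,\omega(\tilde D)$ and $\ell\tilde D$ are homotopic.
\end{lem}

\begin{proof}
Homotopies of paths fix the endpoints.
Say that a path $\alpha$ from $af$ to $bf$ \emph{descends along $f$} if $\nu\alpha\simeq\beta f$ for some $\nu\in T(k)$ and some path $\beta$ from $\nu a$ to $\nu b$.
We may replace $\nu$ by a left multiple, or by any point joined to it by a path.
By Lemma~\ref{lem:tame}, any two elements of $T(k)$ have left multiples that are joined by a path.
So descending paths are stable under concatenation, reversal and left multiplication by $T(k)$.
A loop at $f$ that descends along $f$ transports, along any path from $f$ to $f'$, to a loop that descends along $f'$.
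It suffices to show that $\omega(\tilde D)$ descends along $\tilde D$, since we can then arrange that the multiplier has the form $\nu h$.

Let $\mu=\mu_{q'-1}$ be as in Lemma~\ref{lem:h}.
We first show that $\omega(\mu)$ descends along $\mu$.
The Dickson map $D'$ for $\GL_c(\F_{q'})$ is invariant under diagonal matrices, so $D'=\nu\mu$.
Here $\nu$ is homogeneous, hence tame.
For an elementary matrix $e(\tau)$ we have $D'e(\tau)=D'_{e(\tau^{q'}-\tau)}$.
This loop is contracted by $D'_{e(z(\tau^{q'}-\tau))}$, $z\in\A^1$.
The path $s_i^{\pm1}$ is homotopic to a concatenation of paths $g\,e(\pm\tau)$ with $g\in\SL_c(\F_p)$, and $D'g=D'$.
So $\nu\mu s_i^{\pm1}$ is homotopic to a constant path.

The $\varphi_j$ commute with $\mu$, and $\mu s_i(1)^{\pm1}=\bar s\mu$ for signed transpositions $\bar s$.
Thus $\mu\gamma$ descends along $\mu$ for each of the factors $\gamma=\varphi_is_i^{-1}\varphi_i^{-1}$ and $\gamma=s_i$ of $\epsilon^{-1}$.
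Hence so does $\mu\epsilon^{-1}$.
The loop $\omega(\mu)$ is homotopic to the concatenation of $\mu\epsilon^{-1}$ and $\epsilon\theta^{-1}\mu$, so it descends too.

Each move in Lemma~\ref{lem:h} gives a path $f_\tau$ with $\theta f_\tau\theta^{-1}=f_{\tau^p}$.
The paths $f_\tau$ and $f_{\tau^p}$ are homotopic.
The square $\epsilon(z)f_\tau\epsilon(z)^{-1}$ therefore shows that $\omega(f_0)$ transports to $\omega(f_1)$.
So $\omega(\nu_0\tilde D)$ descends along $\nu_0\tilde D$, and a fortiori along $\tilde D$.
This loop is homotopic to the concatenation of $\omega(\nu_0)\tilde D$ and $\nu_0\,\omega(\tilde D)$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ssec:proof}

Let $\cM=|T|$, on which $|G|$ acts by $f\mapsto f\gamma^{-1}$.
For a sheaf $\cZ\to\B|G|$, a \emph{solution over $\cZ$} is a section of the pullback of $\cM\hq|G|\to\B|G|$.
Solutions can be multiplied on the left by maps $\cZ\to\cM$.
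The bundle $E$ defines $Y\to\B|\GL_c|\to\B|G|$, and the pullback to $Y$ is $|S^t|$.

Let $\Z$ act on $|\GL_r|$ through $\varphi$, and put
\[ \cY_r=\B(|\GL_r|\rtimes\Z)\cup_{S^1}D^2, \]
where a disc is attached along $S^1=\B\Z$.
A homomorphism $\rho\colon\GL_r\to\GL_n$ over $\F_p$ induces a map $\cY_r\to\B|G|$.
It sends $g$ to $\rho(g)\oplus1$ and the generator of $\Z$ to $\theta$, and the disc is filled by $\epsilon$.
We regard $\cY_n$ as a sheaf over $\B|G|$ using $\rho=\mathrm{id}$.
Put $\cW^r_q=|\Lambda^r_q|\hq|\GL_r|$.
The map $\sigma\mapsto\sigma\oplus1$ induces $\cW^n_q\to\cW^c_q$.

\begin{prop}\label{prop:A}
The maps $\cW^n_q\to\B|\GL_n|\to\cY_n$ admit compatible factorizations $\cW^n_q\to\cY'_q\to\cY_n$ such that:
\begin{enumerate}
\item $\colim_q\cY'_q\to\cY_n$ is an equivalence;
\item for each $q$ there is a solution over $\cY'_q\cup_{\cW^n_q}\cW^c_q$.
\end{enumerate}
\end{prop}

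\begin{proof}
Put $\cN'_q=|\Lambda^n_q|\hq(|\GL_n\times\Gm|\rtimes\Z)$.
It maps to $\B(|\GL_n|\rtimes\Z)$ and to $\cY_1$.
Let $\cN_q$ be the fibre of $\cN'_q\to\cY_1$ over the base point.
The map $\cW^n_q\to\cN'_q$ lifts canonically to $\cN_q$.
The fixed point $\sigma=1$ defines $S^1\to\cN'_q$, which lifts to $\cN_q$ by means of the disc in $\cY_1$.
Put
\[ \cY'_q=\cN_q\cup_{S^1}D^2\longrightarrow\cY_n. \]
All of this is compatible with the transition maps, which act on $\cY_1$ through power maps of $\Gm$.

(1) We work on a stalk and omit $R$ from the notation.
The colimit of the spaces $\cY_1$ is $\B(\cG\rtimes\Z)\cup D^2$.
It is simply connected and acyclic, because $\varphi-1=p^j-1$ is invertible on $H_j(\cG;\Z)=\bigwedge^j\cG$ for $j\geq1$.
So $\colim\cN_q=\colim\cN'_q$.
This is the mapping torus of $\varphi$ on
\[ X'=(|\Lambda^n_\infty|\hq\cG)\hq|\GL_n|. \]
The space $X'$ maps to $X=\B|\GL_n|$ with fibre $\Phi_n$, by Lemma~\ref{lem:lang}.

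The fundamental groups of $\colim\cY'_q$ and $\cY_n$ are obtained from those of $X'$ and $X$ by imposing $\varphi(g)=g$.
The map $\pi_1X'\to\pi_1X$ is surjective, and its kernel is a quotient of $\pi_1\Phi_n$, on which $\varphi-1$ is surjective.
So both fundamental groups equal $\pi=R_\perf^\times/(p-1)$.
By Whitehead's theorem and the Wang sequence, it remains to show that $\varphi-1$ is invertible on $H_*(X,X';\Z[\pi])$.

By the Serre spectral sequences of $X'\to X$ and $X\to\B R_\perf^\times$, these groups are finite extensions of subquotients of groups $H_a(R_\perf^\times;N)$, where
\[ N=H_b(\B|\SL_n|;\Q)\otimes\tilde H_{b'}(\Phi_n;\Z)\otimes\Z[\pi]. \]
By Lemmas~\ref{lem:weights} and~\ref{lem:lang}, $N$ is a $\Q$-vector space with positive weights.
The subgroup $U\subset R_\perf^\times$ of $n(p-1)$-th powers acts trivially on $N$.
Indeed, its elements are trivial in $\pi$ and are represented by scalar matrices.
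Scalar matrices are central, and they act on $|\Lambda^n_\infty|$ through $\cG$.
As $R_\perf^\times/U$ is torsion, $H_a(R_\perf^\times;N)$ is a quotient of $\bigwedge^a(U\otimes\Q)\otimes N$.
So it has positive weights, and (1) follows.

(2) Let $|G|\times|G|$ act on $\cM$ by left and right composition.
Map $\cY_1$ to the left copy of $\B|G|$ using $\rho(\lambda)=\diag(\lambda^{w_1},\dots,\lambda^{w_n})$, and map $\cY_n$ to the right copy.
The transformation rules for $\tilde D_\sigma$ say that $\sigma\mapsto\tilde D_\sigma$ is equivariant.
It thus gives a section over $\cN'_q$ of the bundle with fibre $\cM$ twisted on both sides.
On $\cN_q$ the left twist is trivialized, so we obtain a solution $f$ over $\cN_q$.

On $\cW^n_q$, the solution $f$ is $\sigma\mapsto\tilde D_\sigma$.
On $S^1$, trivialize the right twist by the attached disc.
Both twists are then trivialized by $\epsilon$, so $f$ is the loop $\omega(\tilde D)$, for a suitable orientation of $S^1$.

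Choose $\nu$ and $\ell$ as in Lemma~\ref{lem:loop}.
Multiply $f$ on the left by the composite of the projection $\cN_q\to\B\Z=S^1$ with the reverse of $\ell$.
The new solution is null-homotopic on $S^1$, so it extends to $\cY'_q$.
The projection is constant on $\cW^n_q$.
There the new solution is $\nu h\tilde D_\sigma=\nu D_{\sigma\oplus1}$, which extends to $\cW^c_q$ by $\sigma\mapsto\nu D_\sigma$.
\end{proof}

Let $V$, $I_q$ and $I'_q$ be the pullbacks of $\B|\GL_n|$, $\cW^c_q$ and $\cW^n_q$ along $Y\to\B|\GL_c|$.
Put $I=\colim I_q$ and $I'=\colim I'_q$.

\begin{prop}\label{prop:B}
Under the hypotheses of Theorem~\ref{thm:main}, the sheaf $\Lo(V\cup_{I'}I)$ has a section over $Y$.
\end{prop}

\begin{proof}
Let $\Z'=\Z[1/p]$ if $c=2$, and $\Z'=\Q$ otherwise.
Put $K'=K(\Z'(c),2c-1)$ and $K=K(\Q(c),2c-1)$, viewed over $Y$.
By (b), $V$ is the bundle with fibre $|Q_c|$ associated with $E$.
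By (d), it has the same motivic cohomology with $\Z'$-coefficients as the complement of the zero section of $E$.
The Gysin sequence and the hypothesis on $c_c(E)$ give a map $u\colon V\to K'$ that is the fundamental class on each stalk.

Let $\cA$ be the fibre of $u$.
The stalks of $V$ and $K'$ are connected, and $u$ is surjective on $\pi_1$.
For $c\geq3$ this holds because $\pi_1K'=0$.
For $c=2$ it is the surjection $\mathbf K_2^{\mathrm{MW}}\to\mathbf K_2^{\mathrm M}$, with $\varphi$ inverted.
By (c), the stalks of $\cA$ are therefore connected, with torsion homotopy groups and solvable fundamental group.
So they are rationally acyclic.

By (b), the map $I'_q\to I_q$ is locally on $Y$ the product of an open subset of $Y$ with
\[ |\GL_c/\GL_n(\F_q)|\longrightarrow|\GL_c/\GL_c(\F_q)|. \]
The group $\GL_c(\F_q)$ acts trivially on the rational motive of $\GL_c$.
Indeed, we may extend scalars to contain $\F_q$, elementary matrices are homotopic to the identity, and roots of unity act trivially on the rational motive of $\Gm$.
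By transfers and (d), $I'_q\to I_q$ is an isomorphism on rational motivic cohomology.
So the restriction of $V\to K$ to $I'_q$ extends uniquely to $I_q$.
In the colimit we get a map $I'\to V\times_KI$, and we claim that it is an equivalence.

Work on a stalk, with $E$ trivial.
As $V$ is connected, we must show that
\[ |\Lambda^n_\infty|\to|\Lambda^c_\infty|\to K \]
is a fibre sequence.
The motive of $\GL_c$ is the sum of the Tate motives $\bigotimes_{i\in J}\Z(i)[2i-1]$ over the subsets $J\subset\{1,\dots,c\}$ \cite{Pus}.
The motivic cohomology of $R$ vanishes in degrees above the weight, so only $J=\{c\}$ contributes to $H^{2c-1}(\GL_{c,R},\Q(c))$.
This group is therefore one-dimensional.
The pullback of the fundamental class of $Q_c$ is nonzero by Lemma~\ref{lem:weights} and (c), so it is a generator.

The class of $|\Lambda^c_q|=|\GL_c|\to K$ is a multiple of this generator.
The multiple is nonzero, because its pullback along the orbit map $\GL_c\to\Lambda^c_q$ is the pullback of $u$.
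By Lemmas~\ref{lem:weights} and~\ref{lem:lang} and by (c), the sequences
\[ 0\to\pi_i|\Lambda^n_\infty|\to\pi_i|\Lambda^c_\infty|\to\pi_iK\to0 \]
are exact at every base point of $|\Lambda^n_\infty|$.
The first map is bijective on $\pi_0$.
This proves the claim.

Let $\cB$ be the fibre of $I\to K$.
The claim gives a map $\cA\times_Y\cB\to I'$ compatible with $\cA\to V$ and $\cB\to I$.
We get a map from the fibrewise join
\[ \cA*_Y\cB\longrightarrow V\cup_{I'}I. \]
Locally on $Y$, the sheaf $\cA$ has a section and $\cB\simeq|\Lambda^n_\infty|$.
By Lemma~\ref{lem:join}, the map $\cA*_Y\cB\to Y$ is an $\Lo$-equivalence over every sufficiently small affine open subset.
By descent it is an $\Lo$-equivalence, which gives the section.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $V_q=V\times_{\cY_n}\cY'_q$.
By Proposition~\ref{prop:A}(1), the sheaves $V_q\cup_{I'_q}I_q$ have colimit $V\cup_{I'}I$.
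By Proposition~\ref{prop:B}, some $\Lo(V_q\cup_{I'_q}I_q)$ has a section over $Y$.
Proposition~\ref{prop:A}(2) gives a map $V_q\cup_{I'_q}I_q\to|S^t|$ over $Y$.
So $\Lo|S^t|$ has a section, and Proposition~\ref{prop:glue} yields $c$ functions on the perfection of $E$ that cut out the zero section.
Suitable $p$-power powers of them are functions on $E$.
\end{proof}

\section{Applications}

\subsection{Subschemes of smooth affine varieties}

\begin{thm}\label{thm:lci}
Let $Y$ be a smooth affine $k$-scheme and $X\subset Y$ a local complete intersection of pure codimension $c\geq1$.
Suppose that $[X]\in\CH^c(Y)$ vanishes, or that $c\geq3$ and it is torsion.
Then $X$ is a set-theoretic complete intersection in $Y$.
\end{thm}

We use Boratyński's theorem \cite{Bor}: if an ideal of a commutative ring satisfies $J=(g_1,\dots,g_c)+J^2$, then $(g_1,\dots,g_{c-1})+J^{(c-1)!}$ is a quotient of a projective module of rank $c$.

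\begin{proof}
The case $c=1$ is clear, so let $c\geq2$.
Choose an affine étale map $Y'\to Y$, an isomorphism over $X$, such that the normal bundle of $X$ extends to a bundle $E$ on $Y'$.
After shrinking $Y'$ around $X$, there is a section $x$ of $E$ with zero scheme $X$.
Then $c_c(E)$ is the pullback of $[X]$, so Theorem~\ref{thm:main} gives equations $f_1,\dots,f_c$ for the zero section of $E$.
Raising $f_1$ to suitable powers on the components of $Y'$, we may assume that they cut it out with constant multiplicity $m$.

The functions $f_i\circ x$ define a local complete intersection in $Y'$ supported on $X$, with cycle $m[X]$.
The map $Y'\to Y$ is an isomorphism on infinitesimal neighbourhoods of $X$.
So this subscheme is also defined by an ideal $J\subset\cO(Y)$, and $J/J^2$ has $c$ generators $g_1,\dots,g_c$.

By Boratyński's theorem, $J'=(g_1,\dots,g_{c-1})+J^{(c-1)!}$ is the ideal of the zero scheme of a section $x'$ of a rank $c$ bundle $E'$ on $Y$.
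Its zero set is $X$, and near $X$ it is generated by $g_1,\dots,g_{c-1},g_c^{(c-1)!}$.
Hence $c_c(E')=(c-1)!\,m[X]$.
Apply Theorem~\ref{thm:main} to $E'$, and pull the equations back along $x'$.
\end{proof}

\begin{cor}
An irreducible local complete intersection of codimension $c\geq3$ in a smooth affine $k$-scheme is a set-theoretic complete intersection if and only if its cycle class is torsion.
\end{cor}

\begin{proof}
The cycle of a complete intersection with the same support is a positive rational multiple of $[X]$, and its class vanishes.
This proves necessity.
\end{proof}

\subsection{Murthy's question}

The Chow groups of affine space vanish in positive codimension.
Theorem~\ref{thm:lci} therefore gives:

\begin{cor}\label{cor:murthy}
Let $k$ be an infinite field of positive characteristic.
Every local complete intersection of pure codimension $c$ in $\A^N_k$ is the common zero set of $c$ polynomials.
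In particular, this holds for every smooth closed subvariety of codimension $c$.
\end{cor}

\begin{rem}
The hypothesis that $k$ is infinite enters through the general position arguments in Proposition~\ref{prop:homog}.
Over a finite field we obtain the equations only after a finite extension of scalars.
The argument does not apply in characteristic zero.
\end{rem}

\end{document}
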